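# On the factor representations of non-separable C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there exists a unital simple C\*-algebra $A$ which is not of type I and has no representation of type II. Thus the type II part of Glimm's theorem, which Sakai's work left undecided for non-separable algebras, is false in general. In fact, $A^{**}$ is the direct sum of a type I factor and a type III$_1$ factor, so $A$ has exactly two factor representations up to quasi-equivalence. More generally, any unital separable C\*-algebra embeds into such an $A$ of cardinality $\mathfrak c$. No axioms beyond ZFC are used.

## 0. Introduction

A C\*-algebra $A$ is of *type* I if $\pi(A)''$ is a type I von Neumann algebra for every representation $\pi$. By Glimm's theorem [G61], a separable C\*-algebra which is not of type I has uncountably many inequivalent irreducible representations, a factor representation of type II, and a factor representation of type III. Sakai showed that the last conclusion does not require separability ([S66], [S67]).

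The first conclusion does require it. Assuming Jensen's diamond principle, Akemann and Weaver obtained a non type I algebra with a single irreducible representation, that is, a counterexample to Naimark's problem ([AW04]; see also [FH17], [V18]). Recently, Tanaka obtained such an algebra in ZFC [T26]. His algebra has a tracial state, and hence a type II$_1$ representation.

Whether every non type I C\*-algebra has a type II factor representation was left open by Sakai's work (cf. Section 4.6 in [S71]). Even the Calkin algebra needed a special argument, given by Anderson and Bunce under the continuum hypothesis [AB77] and then by Anderson in ZFC [A79]. To our knowledge, no counterexample was known under any set theoretic assumption.

We answer this question in the negative, in ZFC. We construct a unital simple C\*-algebra $A$ with
$$A^{**}\simeq \mathcal B(H)\oplus \mathcal M,$$
where $\mathcal M$ is a factor of type III$_1$ (Theorem 2.1 and Corollary 2.6). So the two factor representations that every non type I algebra must have, an irreducible one and one of type III, can be the only ones.

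We deduce this from two conjugacy properties. Property U$_{\rm p}$ says that all pure states are unitarily conjugate. Property U$_{\rm d}$ says the same about the *diffuse* states, those whose GNS representation has no irreducible subrepresentation. An algebra with both properties will be called a U-*algebra*.

Our strategy comes from Hiatt and Popa's computation of the singular abelian rank of U-factors [HP24]. They list all $\mathfrak c$ potential intertwiners, each one $\mathfrak c$ times, and then run a transfinite induction in which an abstract property of separable subalgebras allows one listed item to be settled permanently at each step. They destroy intertwiners, obtaining many disjoint MASAs. We list pairs of states and create intertwiners, obtaining few disjoint representations. The role of their bicommutant condition is played here by the uniqueness of extension of pure states from certain separable subalgebras.

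An algebra of cardinality $\mathfrak c$ can have $2^{\mathfrak c}$ states, too many for such a list. The main point is therefore Lemma 2.5, which shows that in our construction every diffuse state is a canonical extension of its restriction to a separable subalgebra. This is why no diamond principle is needed.

Several other ingredients have earlier sources. Forcing conjugacy by repeatedly adjoining new generators goes back to [HNN49], and was done for II$_1$ factors in [GKPT24]. The unitaries we adjoin combine the ping-pong argument of [Po75] with relations of the kind found in [K04], and they behave like the stable letters of reduced HNN extensions [U05]. The step that identifies the irreducible representations, Proposition 1.10, adapts the idea of [T26].

All C\*-algebras, inclusions and representations are unital, apart from ideals and hereditary subalgebras. We regard functionals on $A$ as normal functionals on $A^{**}$, and if $D\subset A$ we regard $D^{**}$ as a subalgebra of $A^{**}$. For basic facts about states we refer to [D64].

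## 1. Some abstract properties of states and their extensions

A von Neumann algebra is *diffuse* if it has no minimal projections. A representation $\pi$ of $A$ is diffuse if $\pi(A)''$ is diffuse. Equivalently, $\pi(A)'$ is diffuse, or $\pi$ has no irreducible subrepresentation.

Let $z_A\in A^{**}$ be the supremum of the minimal projections, which is central. A state $\omega$ is diffuse if $\omega(z_A)=0$, or equivalently if its GNS representation $(\pi_\omega,H_\omega,\xi_\omega)$ is diffuse.

**1.1. Definition.** We consider two properties of a C\*-algebra $A$.

U$_{\rm p}$: Any two pure states of $A$ are conjugate by a unitary in $A$.

U$_{\rm d}$: $A$ has diffuse states, and any two of them are conjugate by a unitary in $A$.

We call $A$ a U-*algebra* if it has both.

By Kadison's transitivity theorem, U$_{\rm p}$ holds iff all irreducible representations of $A$ are equivalent. In that case $z_AA^{**}\simeq\mathcal B(H)$. Also, $A$ is then simple, since its only primitive ideal must be $0$.

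**1.2. Proposition.** *If $A$ satisfies* U$_{\rm d}$*, then $\mathcal M=(1-z_A)A^{**}$ is a factor of type* III$_1$.

*Proof.* The normal states of $\mathcal M$ are the diffuse states of $A$, so they are all unitarily conjugate. In particular they agree on the center, and $\mathcal M$ is a factor. Taking supports shows that all non-zero $\sigma$-finite projections of $\mathcal M$ are equivalent. As none of them is minimal, all of them are infinite. Thus $\mathcal M$ is of type III.

If $q\neq0$ is $\sigma$-finite, then the faithful normal states of $q\mathcal Mq$ are conjugate by unitaries of $q\mathcal Mq$. So their modular operators have a common spectrum. Writing $q\mathcal Mq=\mathbb M_2\otimes N$ and using product states, we see that this spectrum contains every $\lambda>0$. Hence Connes' invariant $S(q\mathcal Mq)$ is $[0,\infty)$. $\square$

We will use diffuseness through the following observation.

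**1.3. Lemma.** *Let $M$ be a diffuse von Neumann algebra, $\chi$ a positive normal functional on $M$, and $x\in M$. If $\|qxq\|\leq\chi(q)^{1/2}$ for all projections $q\in M$, then $x=0$.*

*Proof.* The real and imaginary parts of $x$ satisfy the same inequality, so we may assume $x=x^*$. Take a MASA of $M$ containing $x$. It is diffuse, since a minimal projection of a MASA is minimal in $M$. So for any $\delta>0$ it contains a finite partition of unity $\{q_k\}$ with $\chi(q_k)\leq\delta$. Then $\|x\|=\max_k\|q_kxq_k\|\leq\delta^{1/2}$. $\square$

**1.4. Definition.** Let $D\subset B$. A state $\omega$ on $B$ is *full over* $D$ if every functional $\rho$ on $D$ with $0\leq\rho\leq\omega|_D$ has an extension $\tilde\rho$ to $B$ with $0\leq\tilde\rho\leq\omega$.

Fullness over $D$ passes to restrictions to intermediate algebras, and fullness is transitive. If $B$ is the closure of an increasing union of algebras $B_\beta\supset D$ and each $\omega|_{B_\beta}$ is full over $D$, then so is $\omega$: take a pointwise cluster point of the extensions of $\rho$.

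**1.5. Lemma.** *Let $\omega$ be a state on $B$ which is full over $D$. Let $P$ be the projection onto $K=\overline{\pi_\omega(D)\xi_\omega}$ and put $M=(\pi_\omega(D)|_K)''$.*

*(a) $P\pi_\omega(b)|_K\in M$ for all $b\in B$.*

*(b) If $\omega$ is pure, then $\omega|_D$ is pure.*

*(c) If $\omega|_D$ is diffuse, then $\omega$ is diffuse.*

*Proof.* Let $N=\pi_\omega(B)'$ and $N_0=\{T\in N\mid TP=PT\}$. Restriction to $K$ is a normal $*$-homomorphism $r:N_0\to M'$. It is injective because $\xi_\omega$ is separating for $N$.

We claim that $r$ is onto. Let $q\in M'$ be a projection. By fullness, the functional $d\mapsto\langle\pi_\omega(d)q\xi_\omega,\xi_\omega\rangle$ extends to a positive functional majorized by $\omega$. This extension is given by some $T\in N$ with $0\leq T\leq1$, and we have $PT|_K=q$. These conditions force $T$ to be $1$ on $qK$ and $0$ on $(1-q)K$. So $T\in N_0$ and $r(T)=q$, which proves the claim.

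Since $P\pi_\omega(b)|_K$ commutes with $r(N_0)=M'$, we get (a). If $N=\mathbb C$ then $M'=\mathbb C$, which gives (b).

For (c), suppose $e\in N$ is a minimal projection, and define a normal state $\chi$ on $N$ by $eTe=\chi(T)e$. The operator $x=Pe|_K\in M'$ is non-zero, because $e\xi_\omega\neq0$. If $q\in M'$ is a projection and $\tilde q=r^{-1}(q)$, then
$$\|qxq\|\leq\|\tilde qe\tilde q\|=\|e\tilde qe\|=\chi(\tilde q)\leq\chi(\tilde q)^{1/2}.$$
As $M'$ is diffuse, this contradicts Lemma 1.3. $\square$

The next lemma extends to arbitrary states the familiar fact that a pure state remains pure on many separable subalgebras (cf. [AW04]).

**1.6. Lemma.** *Let $\mathcal F$ be an upward directed family of separable subalgebras of $B$, with union $B$. Assume that $\mathcal F$ contains the closure of the union of any increasing sequence of its members. Then each state $\omega$ on $B$ is full over some $D\in\mathcal F$.*

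*Proof.* For a subalgebra $D\subset B$ and $a=a^*\in D$, let
$$m_D(a)=\inf\{\omega(b)\mid b\in D,\ b\geq0,\ b\geq a\}.$$
This function is sublinear and bounded by $\|a\|$, hence continuous.

Choose $D_0\subset D_1\subset\cdots$ in $\mathcal F$ such that $D_{n+1}$ contains a minimizing sequence for $m_B(a)$, for each $a$ in a countable dense set of self-adjoint elements of $D_n$. Then $D=\overline{\bigcup_nD_n}$ belongs to $\mathcal F$, and $m_D=m_B$ on its self-adjoint part.

If $0\leq\rho\leq\omega|_D$, then $\rho\leq m_D$. By the Hahn–Banach theorem, $\rho$ has a self-adjoint extension $\tilde\rho\leq m_B$. For $b\geq0$ we get $\tilde\rho(b)\leq m_B(b)\leq\omega(b)$ and $-\tilde\rho(b)\leq m_B(-b)=0$. $\square$

We now describe the unitaries that will implement U$_{\rm d}$.

**1.7. Definition.** Let $D\subset B$ and let $\varphi^+,\varphi^-$ be states on $D$. A *ping-pong triple over $D$ with states $\varphi^\pm$* consists of a unitary $u\in B$ and projections $p^+,p^-\in B$ such that
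$$u(1-p^-)u^*=p^+,\qquad p^+dp^-=0,\qquad p^\pm dp^\pm=\varphi^\pm(d)p^\pm\qquad(d\in D).\tag{1}$$
Write $u^+=u$ and $u^-=u^*$. A *reduced word in $u$ over $D$* is a product
$$y=d_0u^{\varepsilon_1}d_1\cdots u^{\varepsilon_n}d_n,\qquad n\geq1,\quad d_k\in D,\quad\varepsilon_k=\pm,$$
in which $\varphi^{\varepsilon_{k+1}}(d_k)=0$ whenever $1\leq k<n$ and $\varepsilon_k=-\varepsilon_{k+1}$.

The reduced words and $D$ span a dense subspace of $C^*(D,u)$. Indeed, if a coefficient $d_k$ violates the condition, subtracting the scalar $\varphi^{\varepsilon_{k+1}}(d_k)$ from it changes the word by a multiple of a shorter word.

We record how a reduced word $y$ interacts with $p^\pm$. By (1), we have $u^\varepsilon(1-p^{-\varepsilon})=p^\varepsilon u^\varepsilon$ for both signs, and $p^{-\varepsilon_k}d_kp^{\varepsilon_{k+1}}=0$ for $1\leq k<n$. Let $w=u^{\varepsilon_1}d_1\cdots u^{\varepsilon_n}$. Applying these two relations alternately, from right to left, gives $w(1-p^{-\varepsilon_n})=p^{\varepsilon_1}w(1-p^{-\varepsilon_n})$. Therefore
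$$y=d_0p^{\varepsilon_1}b+b'p^{-\varepsilon_n}d_n\qquad\text{for some }b,b'\in B.\tag{2}$$

**1.8. Lemma.** *Let $(u,p^+,p^-)$ be a ping-pong triple over $D\subset B$, with diffuse states $\varphi^\pm$.*

*(a) If $\omega$ is a state on $B$ and $\omega|_D$ is pure, then $\omega$ vanishes on all reduced words and on $dp^\pm d^*$ for all $d\in D$. In particular, pure states of $D$ extend uniquely to $C^*(D,u)$.*

*(b) Each state $\rho$ on $D$ has a unique state extension $\bar\rho$ to $C^*(D,u)$ that vanishes on the reduced words. This extension is full over $D$.*

*(c) $\overline{\varphi^-}(u^*xu)=\overline{\varphi^+}(x)$ for all $x\in C^*(D,u)$.*

*(d) For each reduced word $y$ there is a positive functional $\chi$ on $D$ such that $\|e^*ye\|\leq\chi(ee^*)^{1/2}$ for all contractions $e\in D$.*

*Proof.* (a) Let $s\in D^{**}$ be the support of $\omega|_D$, so that $s\leq z_D$. By normality, (1) holds for $d\in D^{**}$. Since $\varphi^\pm$ are diffuse,
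$$p^\pm d^*sdp^\pm=\varphi^\pm(d^*sd)p^\pm=0\qquad(d\in D).$$
Thus $sDp^\pm=0$, and (2) gives $sys=0$ for every reduced word $y$. Now use $\omega=\omega(s\,\cdot\,s)$.

(b) The states of $C^*(D,u)$ that vanish on the reduced words form a weak\* compact convex set, on which restriction to $D$ is injective. By (a), the image contains all pure states of $D$. By the Krein–Milman theorem it contains all states. The inverse map $\rho\mapsto\bar\rho$ is affine, which implies fullness.

(c) Let $\theta=\overline{\varphi^-}(u^*\cdot u)$. If $d\in\ker\varphi^+$, then $u^*du$ is reduced. So $\theta|_D=\varphi^+$, and it remains to show that $\theta(y)=0$ for each reduced word $y$.

By linearity, we may assume that each of $d_0,d_n$ is either $1$ or in $\ker\varphi^+$. In $u^*yu$, cancel the first two letters if $d_0=1$ and $\varepsilon_1=+$. Cancel the last two if $d_n=1$ and $\varepsilon_n=-$. The result is a reduced word, unless $n=2$ and both cancellations occur. In that case $y=ud_1u^*$, so $u^*yu=d_1\in\ker\varphi^-$. In all cases $\theta(y)=0$.

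(d) By (1) and (2),
$$\|e^*ye\|\leq\|b\|\,\varphi^{\varepsilon_1}(d_0^*ee^*d_0)^{1/2}+\|b'\|\,\varphi^{-\varepsilon_n}(d_nee^*d_n^*)^{1/2}.$$
So we can take $\chi=2\|b\|^2\varphi^{\varepsilon_1}(d_0^*\cdot d_0)+2\|b'\|^2\varphi^{-\varepsilon_n}(d_n\cdot d_n^*)$. $\square$

**1.9. Lemma.** *Given any states $\varphi^\pm$ on a C\*-algebra $D$, some C\*-algebra containing $D$ contains a ping-pong triple over $D$ with states $\varphi^\pm$.*

*Proof.* Represent $D$ faithfully on $K$. Let $L$ be an infinite dimensional Hilbert space whose dimension is at least that of each of $K$, $H_{\varphi^+}$, $H_{\varphi^-}$. Let $D$ act on
$$K\oplus(H_{\varphi^+}\otimes L)\oplus(H_{\varphi^-}\otimes L),$$
and let $p^\pm$ be the projection onto $\xi_{\varphi^\pm}\otimes L$. The last two relations in (1) hold. The four projections $p^\pm$, $1-p^\pm$ all have rank $\dim L$, so some unitary $u$ satisfies the first relation. $\square$

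We end this section by showing how to obtain U$_{\rm p}$ without losing U$_{\rm d}$. The idea, which is used in [T26] for the CAR algebra, is to adjoin unitaries that are determined by the old algebra away from a single pure state.

A state $\psi$ on $B$ is *exposed* if there is $h\in B_+$ such that $\psi$ is the only state vanishing at $h$. An algebra $B\neq\mathbb C$ is *purely infinite simple* if for each non-zero $a\in B_+$ there is $x\in B$ with $x^*ax=1$. In such an algebra, any projection is subequivalent to any non-zero projection, and there are no minimal projections. Moreover, $B$ has real rank zero [Z90]. Hence for $h\in B_+$, the algebra $\overline{hBh}$ has an approximate unit which is an increasing sequence of projections [BP91].

**1.10. Proposition.** *Let $B$ be purely infinite simple, with property* U$_{\rm d}$*, and assume that all its pure states are exposed. Then $B$ is contained in a* U*-algebra generated by $B$ and at most $|B|$ unitaries.*

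*Proof.* Choose pure states $\{\psi_i\}_{i\in I}$, one for each equivalence class of irreducible representations, and fix an index $0\in I$. Let $h_i$ expose $\psi_i$. The $h_i$ are distinct, so $|I|\leq|B|$.

Let $s_i\in B^{**}$ be the kernel projection of $h_i$. It supports only the state $\psi_i$, so it is minimal. Take the differences of an increasing approximate unit of projections of $\overline{h_iBh_i}$. This gives mutually orthogonal non-zero projections $f_{i,n}\in B$ with $\sum_nf_{i,n}=1-s_i$. There are infinitely many of them, since $s_i\notin B$.

For $i\neq0$, choose partial isometries $w_{i,n}\in B$ by going back and forth. Let $w_{i,1}$ carry $f_{i,1}$ into $f_{0,1}$. Let $w_{i,2}$ carry a subprojection of $f_{i,2}$ onto the rest of $f_{0,1}$. Let $w_{i,3}$ carry the rest of $f_{i,2}$ into $f_{0,2}$, and so on. Then $w_i=\sum_nw_{i,n}\in B^{**}$ satisfies
$$w_i^*w_i=1-s_i,\qquad w_iw_i^*=1-s_0.$$

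Represent $B$ on $H=\bigoplus_iH_{\psi_i}$, let $\pi$ be the normal extension of this representation to $B^{**}$, and put $\xi_i=\xi_{\psi_i}$. Then $\pi(s_i)$ is the projection onto $\mathbb C\xi_i$. Hence
$$v_i=\pi(w_i)+\langle\,\cdot\,,\xi_i\rangle\xi_0\qquad(i\neq0)$$
is a unitary. Let $\tilde B=C^*(B,v_i:i\neq0)\subset\mathcal B(H)$. An operator commuting with $B$ is scalar on each $H_{\psi_i}$, and $v_i\xi_i=\xi_0$. So $\tilde B$ acts irreducibly on $H$.

Now let $\sigma$ be any representation of $\tilde B$, on a space $K$. Let $\bar\sigma$ be the normal extension of $\sigma|_B$ to $B^{**}$, and put $K_i=\bar\sigma(s_i)K$. The relations $v_iw_{i,n}^*w_{i,n}=w_{i,n}$ hold in $\tilde B$, and they imply
$$\sigma(v_i)\bar\sigma(1-s_i)=\bar\sigma(w_i).\tag{3}$$
In particular, the unitary $\sigma(v_i)$ carries $K_i$ onto $K_0$. There are two cases.

(i) *$K_0\neq0$.* Choose a unit vector $\eta_0\in K_0$, and let $\eta_i=\sigma(v_i)^*\eta_0\in K_i$ for $i\neq 0$. The vector $\eta_i$ induces $\psi_i$ on $B$, and the $\psi_i$ are mutually inequivalent. So $b\xi_i\mapsto\sigma(b)\eta_i$ defines an isometry $V:H\to K$ intertwining $\pi$ and $\bar\sigma$. We have $Vv_i=\sigma(v_i)V$, on $\xi_i$ by the choice of $\eta_i$ and on $\xi_i^\perp$ by (3). Thus $\sigma$ contains the identity representation of $\tilde B$.

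(ii) *$K_0=0$.* Then all $K_i$ are $0$, so $\sigma|_B$ is diffuse. By (3), $\sigma(v_i)=\bar\sigma(w_i)$. Hence $\sigma(\tilde B)''=\sigma(B)''$, and $\sigma$ is diffuse.

An irreducible representation must fall under (i). This proves U$_{\rm p}$.

The GNS representation of a diffuse state $\omega$ of $\tilde B$ must fall under (ii). So $\omega|_B$ is diffuse. It also determines $\omega$, because in any $*$-polynomial we can replace each $v_i$ by $w_i\in B^{**}$. Consequently, a unitary of $B$ that conjugates the restrictions of two diffuse states of $\tilde B$ conjugates the states themselves.

Finally, extend a diffuse state of $B$ to $\tilde B$. The resulting GNS representation is not a multiple of the identity representation, whose restriction to $B$ is a sum of irreducibles. It therefore has a non-zero diffuse subrepresentation. So $\tilde B$ has diffuse states, and U$_{\rm d}$ holds. $\square$

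## 2. Constructing C\*-algebras with two factor representations

In this section we construct U-algebras by adjoining ping-pong triples, one at a time, along the ordinals smaller than $\mathfrak c$.

**2.1. Theorem.** *Any separable unital C\*-algebra embeds unitally into a* U*-algebra of cardinality $\mathfrak c$.*

We first describe the structure that is maintained during the induction. Fix a separable C\*-algebra $C$.

**2.2. Definition.** A *tower of length $\gamma$* over $C$ consists of a C\*-algebra $E\supset C$ and, for each ordinal $j<\gamma$, a unitary $u_j\in E$, projections $p_j^\pm\in E$, and a countable set $S_j\subset[0,j)$. We require that $S_i\subset S_j$ whenever $i\in S_j$, and that condition $(*)$ below holds.

Call a set $S\subset[0,\gamma)$ *closed* if $S_j\subset S$ for all $j\in S$. For closed $S$, put
$$A_S=C^*(C,u_j:j\in S),$$
and let $A=A_{[0,\gamma)}$. The projections $p_j^\pm$ are not among the generators of $A$. The largest closed set that omits $j$ is
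$$T(j)=\{i<\gamma\mid i\neq j,\ j\notin S_i\},$$
and it contains $[0,j)$. The condition is:

$(*)$ For each $j<\gamma$, $(u_j,p_j^+,p_j^-)$ is a ping-pong triple over $A_{T(j)}$. Its states $\varphi_j^\pm$ are full over $A_{S_j}$ and have diffuse restrictions to $A_{S_j}$.

By Lemma 1.5(c), the states $\varphi_j^\pm$ are diffuse on $A_T$ for every closed $T$ with $S_j\subset T$ and $j\notin T$. So Lemma 1.8 applies to $u_j$ over each such $A_T$.

For closed $S$ and $j\leq\gamma$, put $S[j]=S\cup[0,j)$. These sets are closed, and the algebras $A_{S[j]}$ form a continuous increasing chain from $A_S$ to $A$. We say that a state on $A$ is *carried by* $S$ if, for each $j<\gamma$ outside $S$, it vanishes on all reduced words in $u_j$ over $A_{S[j]}$. By induction along the chain, such a state is determined by its restriction to $A_S$.

**2.3. Lemma.** *Let $S$ be a closed set in a tower.*

*(a) A pure state of $A_S$ has a unique state extension to $A$. This extension is carried by $S$, and it is pure on every algebra between $A_S$ and $A$.*

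*(b) Each state $\rho$ of $A_S$ has a unique extension to $A$ carried by $S$, and this extension is full over $A_S$. It extends further to a state $\hat\rho$ on $E$ such that*
$$\hat\rho(dp_j^\pm d^*)=0\qquad(j\notin S,\ d\in A_{T(j)}).\tag{4}$$

*(c) A state carried by $S$ is carried by every closed set containing $S$. Its conjugates by unitaries of $A_S$ are carried by $S$.*

*Proof.* (a) Recall that if a pure state has a unique extension, then that extension is pure. We can therefore prove uniqueness of the extension to $A_{S[j]}$ by induction on $j$, using Lemma 1.8(a) at successor steps and continuity at limit steps. The same lemma shows that the extension is carried by $S$. Since states of an intermediate algebra extend to $A$, uniqueness and purity hold on all intermediate algebras.

(b) Let $\mathcal K$ be the weak\* closed convex hull of the states on $E$ whose restriction to $A_S$ is pure. If $j\notin S$, then $S\subset T(j)$, so by (a) each of these states is pure on $A_{T(j)}$. By (a) and Lemma 1.8(a), all members of $\mathcal K$ satisfy (4) and restrict to states of $A$ carried by $S$.

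By the Krein–Milman theorem, every state of $A_S$ extends to a member of $\mathcal K$. The extension to $A$ carried by $S$ is unique, so it depends affinely on $\rho$. This implies fullness.

(c) The proof of (b) shows that the states carried by $S$ form the weak\* closed convex hull of the states on $A$ that are pure on $A_S$. The latter set is invariant under the unitaries of $A_S$, and by (a) it increases with $S$. $\square$

**2.4. Lemma.** *Given a tower of length $\gamma$, a countable closed set $S$, and diffuse states $\rho^\pm$ on $A_S$, the tower can be extended to length $\gamma+1$ so that $S_\gamma=S$ and $\varphi_\gamma^\pm|_{A_S}=\rho^\pm$. Also, the inductive limit of a chain of extensions of towers is a tower.*

*Proof.* Take states $\hat\rho^\pm$ on $E$ as in Lemma 2.3(b). By Lemma 1.9, some $E'\supset E$ contains a ping-pong triple $(u_\gamma,p_\gamma^+,p_\gamma^-)$ over the whole of $E$, with states $\hat\rho^\pm$. Put $S_\gamma=S$. By Lemma 2.3(b), condition $(*)$ holds for the new index.

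Let $j<\gamma$, and let $T(j)$ refer to the old tower. If $j\in S$, this set does not change and there is nothing to check. If $j\notin S$, it acquires the element $\gamma$. So we must check $(*)$ over $C^*(D,u_\gamma)$, where $D=A_{T(j)}\supset A_S$.

For $d\in D$ and any signs $\varepsilon,\delta$, (4) gives
$$p_\gamma^\varepsilon\,dp_j^\delta d^*\,p_\gamma^\varepsilon=\hat\rho^\varepsilon(dp_j^\delta d^*)\,p_\gamma^\varepsilon=0.$$
Thus $p_\gamma^\varepsilon Dp_j^\delta=0$. By (2), it follows that $p_j^\delta yp_j^{\delta'}=0$ for all signs $\delta,\delta'$ and all reduced words $y$ in $u_\gamma$ over $D$.

The states $\hat\rho^\pm|_D$ are diffuse by Lemma 1.5(c). So Lemma 1.8(b), applied to $u_\gamma$, gives extensions $\overline{\varphi_j^\pm}$ of $\varphi_j^\pm$ to $C^*(D,u_\gamma)$ that vanish on these words. It follows that $(u_j,p_j^+,p_j^-)$ is a ping-pong triple over $C^*(D,u_\gamma)$ with states $\overline{\varphi_j^\pm}$. These states are full over $D$, hence over $A_{S_j}$. This proves $(*)$.

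In an inductive limit, $A_{T(j)}$ is the closure of the union of its earlier versions, on which the states $\varphi_j^\pm$ extend one another. Both (1) and fullness pass to this closure. $\square$

The next lemma is what makes a list of length $\mathfrak c$ sufficient.

**2.5. Lemma.** *In any tower the following hold.*

*(a) Every pure state of $A$ is exposed.*

*(b) Every diffuse state of $A$ has diffuse restriction to $A_S$, for all closed $S$.*

*(c) Every diffuse state of $A$ is carried by a countable closed set.*

*Proof.* Each $j$ belongs to the countable closed set $S_j\cup\{j\}$, and unions of closed sets are closed. So the algebras $A_S$, with $S$ countable and closed, satisfy the assumptions of Lemma 1.6.

(a) Let $\psi$ be pure. By Lemmas 1.6 and 1.5(b), $\psi$ is pure on some separable $A_S$. Let $L=\{d\in A_S\mid\psi(d^*d)=0\}$. Choose a dense sequence $(d_n)$ in the unit ball of $L$ and put $h=\sum_n2^{-n}d_n^*d_n$. Then $\psi(h)=0$.

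Any state that vanishes at $h$ vanishes on $L+L^*$, which by purity is the kernel of $\psi|_{A_S}$ ([D64], 2.9.1). It therefore agrees with $\psi$ on $A_S$, and by Lemma 2.3(a) it equals $\psi$.

(b) Let $\omega$ be diffuse, and suppose $\pi_\omega|_{A_S}$ has an irreducible subrepresentation. A unit vector in it induces a state of $A$ that is pure on $A_S$, and hence pure on $A$ by Lemma 2.3(a). This is impossible, since $\pi_\omega$ is diffuse.

(c) Let $\omega$ be diffuse. By Lemma 1.6, it is full over $A_S$ for some countable closed $S$. Use the notation of Lemma 1.5 with $D=A_S$, and put $\Phi(x)=P\pi_\omega(x)|_K$. Then $\Phi$ is an $A_S$-bimodular contraction from $A$ into $M$. By (b), $M$ is diffuse.

Let $j\notin S$, and let $y$ be a reduced word in $u_j$ over $A_{S[j]}$. By Lemma 1.8(d), there is a positive functional $\chi$ on $A_S$ such that
$$\|\Phi(e)^*\Phi(y)\Phi(e)\|\leq\chi(ee^*)^{1/2}\qquad(e\in A_S,\ \|e\|\leq1).$$
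Identify $M$ with a direct summand of $A_S^{**}$, so that $\chi$ restricts to a normal functional on $M$. By Kaplansky's density theorem, any projection $q\in M$ is a strong\* limit in $A_S^{**}$ of contractions from $A_S$. Hence $\|q\Phi(y)q\|\leq\chi(q)^{1/2}$.

Since $\Phi(y)\in M$, Lemma 1.3 gives $\Phi(y)=0$. Thus $\omega(y)=\langle\Phi(y)\xi_\omega,\xi_\omega\rangle=0$. $\square$

*Proof of Theorem 2.1.* Let $C_0$ be the given algebra and put $C=C([0,1],C_0\otimes\mathcal O_2)$. Then $C$ contains $C_0$, as well as isometries $t_1,t_2$ with orthogonal ranges. For any state $\rho$ of $C_0\otimes\mathcal O_2$, the state $f\mapsto\int_0^1\rho(f(t))\,dt$ is diffuse, because the center of its von Neumann algebra contains $L^\infty[0,1]$. So every non-zero positive element of $C$ is non-zero under some diffuse state.

*The induction.* A *task* in a tower is a triple $(S,\rho^+,\rho^-)$, where $S$ is a countable closed set and $\rho^\pm$ are diffuse states on $A_S$. A tower of length less than $\mathfrak c$ has at least one task and at most $\mathfrak c$ tasks. A task remains a task in any extension of the tower.

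Let $\{(\beta_\gamma,\nu_\gamma)\}_{\gamma<\mathfrak c}$ list $\mathfrak c\times\mathfrak c$, with each pair occurring $\mathfrak c$ times. Start with the tower $E=C$ of length $0$, and take inductive limits at limit ordinals. When the tower of length $\gamma$ has been constructed, list its tasks as $\{X_{\gamma,\nu}\}_{\nu<\mathfrak c}$. Then apply Lemma 2.4 to the task $X_{\beta_\gamma,\nu_\gamma}$ if $\beta_\gamma\leq\gamma$, and to $X_{0,0}$ otherwise.

We obtain a tower of length $\mathfrak c$, whose algebra $A$ has cardinality $\mathfrak c$. Since $\mathfrak c$ has uncountable cofinality, each of its tasks was listed at some stage. Therefore:

$(**)$ For every task $(S,\rho^+,\rho^-)$ there is $j<\mathfrak c$ with $S_j=S$ and $\varphi_j^\pm|_{A_S}=\rho^\pm$.

*The algebra $A$ satisfies* U$_{\rm d}$. By Lemma 2.3(b) with $S=\emptyset$, together with Lemma 1.5(c), each diffuse state of $C$ extends to a diffuse state of $A$. In particular, $A$ has diffuse states.

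Let $\omega^+,\omega^-$ be two of them. By Lemmas 2.5(c) and 2.3(c), one countable closed set $S$ carries both. Their restrictions $\rho^\pm$ to $A_S$ are diffuse by Lemma 2.5(b). Take $j$ as in $(**)$ and put $S'=S\cup\{j\}$, which is closed.

Since $j\notin S$, the states $\omega^\pm$ vanish on the reduced words in $u_j$ over $A_S$. So they restrict to $\overline{\rho^\pm}$ on $A_{S'}=C^*(A_S,u_j)$. By Lemma 1.8(c), the states $\omega^-(u_j^*\cdot u_j)$ and $\omega^+$ agree on $A_{S'}$. By Lemma 2.3(c), both are carried by $S'$. Hence they are equal.

*A purely infinite simple quotient.* Let $J=\{a\in A\mid a(1-z_A)=0\}$ and $B=A/J$. As diffuse states of $C$ extend to diffuse states of $A$, we have $J\cap C=0$. Thus $C\subset B$.

All diffuse states of $A$ vanish on $J$, so they correspond exactly to the diffuse states of $B$. Hence $B$ satisfies U$_{\rm d}$. A pure state of $B$ lifts to a pure state of $A$, which by Lemma 2.5(a) is exposed by some $h$. The image of $h$ in $B$ then exposes the given state.

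Let $a\in A_+\setminus J$. Choose a diffuse state $\omega$ with $\omega(a)>0$, and a countable closed $S$ with $a\in A_S$. The states $\rho^+=\omega|_{A_S}$ and $\rho^-=\rho^+(t_2^*\cdot t_2)$ are diffuse. Take $j$ as in $(**)$. Since $\rho^-(t_1t_1^*)=0$, (1) gives $p_j^-t_1=0$. So the isometry $x=u_jt_1\in A$ satisfies $x=p_j^+x$, and
$$x^*ax=x^*p_j^+ap_j^+x=\omega(a)1.$$
This shows that $B$ is purely infinite simple.

By Proposition 1.10, $B$ embeds into a U-algebra of cardinality $\mathfrak c$. $\square$

**2.6. Corollary.** *There exists a unital simple C\*-algebra $A$, of cardinality $\mathfrak c$, such that $A^{**}\simeq\mathcal B(H)\oplus\mathcal M$ with $\mathcal M$ a factor of type* III$_1$*. In particular, $A$ is not of type* I*, it has no representation of type* II*, and it has exactly two factor representations up to quasi-equivalence.*

*Proof.* Take a U-algebra $A$ from Theorem 2.1. Simplicity and the form of $A^{**}$ follow from the remarks after Definition 1.1 and from Proposition 1.2. The quasi-equivalence classes of representations of $A$ correspond to the central projections of $A^{**}$, and each representation generates the corresponding direct summand. $\square$

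## 3. Further considerations

*3.1. The number of disjoint representations.* The singular abelian rank studied in [HP24] measures how many mutually disjoint singular MASAs a II$_1$ factor contains. One can likewise ask how many mutually disjoint non-zero representations a C\*-algebra has. For a separable non type I algebra there are uncountably many, by Glimm's theorem. For an arbitrary non type I algebra there are at least two, an irreducible one and one which is of type III. Corollary 2.6 shows that this bound is attained.

*3.2. The continuum hypothesis.* In [HP24], the continuum hypothesis keeps the algebras built at intermediate stages separable. Here the intermediate algebras may be non-separable, and the algebras $A_S$ with $S$ countable and closed take their place. This is why $(*)$ is imposed over $A_{T(j)}$, and not merely over the algebra generated before step $j$. It lets us rebuild $A$ from any $A_S$ by adjoining one ping-pong unitary at a time.

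*3.3. Smaller and nuclear examples.* A counterexample to Naimark's problem cannot be generated by fewer than $\mathfrak c$ elements [AW04]. So the U-algebras in Theorem 2.1 have the least possible density character. We do not know whether, when the continuum hypothesis fails, there is always a non type I algebra of density character $\aleph_1$ without type II representations. Our construction also gives no control over nuclearity, and we do not know whether a U-algebra can be nuclear.
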